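\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{com}{Comment}
\newcommand{\R}{\mathbf{R}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}

\title{Real quadratic Julia sets whose dimension stays away from two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a uniform bound $\delta<2$ for the Hausdorff dimension of the Julia
sets of the infinitely renormalizable real polynomials $z^2+c$ whose
renormalizations all have the combinatorics closest to the Chebyshev one.
The sequence of periods is arbitrary, so period doubling, period tripling and
all their mixtures are included. The proof uses no computer.
\end{abstract}

\section{Introduction and statement of the results}

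Let $J_c$ be the Julia set of $f_c(z)=z^2+c$, and write $HD$ for Hausdorff
dimension. For complex $c$ this set can be very large. It can have dimension
$2$ (Shishikura \cite{Sh}) and positive area (Buff and Ch\'eritat \cite{BC}).
Positive area occurs even for infinitely renormalizable maps with stationary
combinatorics (Avila and Lyubich \cite{AL3}). None of these constructions
produces a real parameter.

Levin and Zinsmeister \cite{LZ} asked whether
$\sup\{HD(J_c): c\in\R\}$ equals $2$. They proved that it exceeds $4/3$, and
named the infinitely renormalizable maps as the natural candidates for large
dimension. These maps are also the only real candidates for positive area
\cite{L}. The Feigenbaum Julia set is now known to have dimension greater
than $1.49$ \cite{DGT}.

Upper bounds for infinitely renormalizable maps are of two kinds. Avila and
Lyubich \cite{AL1,AL2} obtained dimension less than $2$ for certain
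combinatorics of sufficiently high period. Dudko and Sutherland \cite{DS}
obtained it for period doubling, by a computer-assisted argument based on the
self-similarity of the Feigenbaum fixed point. (Zhang \cite{Zh} has adapted
their strategy to the quartic Fibonacci map.) As far as we know, no other
stationary real combinatorics of small period has been treated, not even
period tripling.

We use a different method, which needs neither large periods nor
self-similarity. Measure the depth of a non-real point by Poisson kernels at
the real preimages of $0$. Under suitable derivative bounds, an orbit can get
deeper only by passing close to the imaginary axis. But all critical values
are real, so the terms of the Poincar\'e series are subharmonic in the upper
half-plane. This makes the imaginary direction the least likely one.

To state the result, let $F$ be an even polynomial which maps
$I=[-\beta,\beta]$ into itself, fixes $\beta$, and satisfies $F'>0$ on
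$(0,\beta]$. We say that $F$ has a renormalization of \emph{Chebyshev type},
of period $p\ge2$, if there is a smaller interval $I'=[-\beta',\beta']$ with
\begin{gather*}
F^p(I')\subset I',\qquad F^p(\beta')=-\beta',\\
F(I')\subset[-\beta,-\beta'],\qquad F^j(I')\subset[\beta',\beta]\quad(1<j<p).
\end{gather*}
The renormalization is $\hat F=-F^p$ on $I'$, and it is a map of the same kind
as $F$. Let $\cL$ be the set of real $c$ for which this operation can be
repeated forever, starting from $f_c$. By kneading theory, every sequence of
periods $p_n\ge 2$ occurs. Every real renormalization of period $2$ or $3$,
and every primitive one of period $4$, is of Chebyshev type.

\begin{theo}\label{t1}
There is $\delta<2$ such that $HD(J_c)\le\delta$ for all $c\in\cL$. In
particular this holds, and $J_c$ has zero area, for every infinitely
renormalizable real $f_c$ whose successive periods are at most $4$.
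\end{theo}

The method also says something about general real parameters. Suppose that $0$
is not periodic. Call $\zeta$ \emph{precritical} if $f_c^n(\zeta)=0$ for some
$n\ge1$, and put
$$M(\zeta)=|(f_c^n)'(\zeta)|.$$

\begin{theo}\label{t2}
Let $c\in(-2,1/4)$, and let all real cycles of $f_c$ be repelling. If
$M(\zeta)\ge17/4$ at every purely imaginary precritical point, then
$HD(J_c)\le\delta$.
\end{theo}

\begin{com}
For $p_n\equiv2$, Theorem \ref{t1} gives the theorem of Dudko and Sutherland,
with a proof whose numerical inequalities can all be checked by hand. For
$p_n\equiv p$ large, the maps are those of \cite{AL1}. We have not tried to
optimize $\delta$, and our value is very close to $2$.
\end{com}

\begin{com}
We do not settle the question of Levin and Zinsmeister for all real $c$.
The hypothesis of Theorem \ref{t2} can fail near saddle-node bifurcations: for
$c$ near $-7/4$ there is an imaginary precritical point with $M$ close to $1$.
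Theorem \ref{t2} shows that a real quadratic Julia set of positive area must
contain a weakly expanding imaginary precritical point, with $M<17/4$.
\end{com}

\begin{com}
The idea that measure is governed by a drift through the scales comes from
\cite{BKNS,AL2,LS}. Inequality (\ref{step}) below is a form of Julia's lemma,
and the convexity of integral means that we use is classical. The first half
of the proof of Lemma \ref{lreal} follows Guckenheimer \cite{G}. The control
of inverse branches in Section \ref{s3} is in the spirit of Epstein \cite{E}.
\end{com}

\section{Proof of the theorems}

We write $f=f_c$ and $J=J_c$, where $c\in(-2,1/4)$ and $0$ is not periodic.
Thus $J\subset\{|z|\le2\}$. We put $M(0)=1$, so that
$M(\zeta)=2|\zeta|M(f(\zeta))$ for precritical $\zeta$. We say that $f$ has
\emph{property} $(\mu,C)$ if $M\ge\mu$ at all real precritical points and
$M\ge C$ at all purely imaginary ones.

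\begin{lem}\label{lmain}
There is $\delta<2$ such that $HD(J)\le\delta$ whenever $f$ has property
$(2,4)$ or property $(27/16,\,17/4)$.
\end{lem}

\begin{lem}\label{lreal}
If all real cycles of $f$ are repelling, then $M\ge27/16$ at all real
precritical points.
\end{lem}

\begin{lem}\label{lcheb}
If $c\in\cL$, then $f$ has property $(2,4)$.
\end{lem}

Theorem \ref{t1} follows from Lemmas \ref{lmain} and \ref{lcheb}, and
Theorem \ref{t2} from Lemmas \ref{lmain} and \ref{lreal}. We prove the first
two lemmas here and the third in Section \ref{s3}.

\paragraph{Proof of Lemma \ref{lmain}.}
Let $(\mu,C)$ be either of the two pairs.

\emph{Step 1: a pointwise inequality.}
Let $Z$ consist of $0$ and the real precritical points. For $z\notin\R$ put
$$P(z,\zeta)=\frac{|\im z|}{|z-\zeta|^2},\qquad
W(z)=\sup_{\zeta\in Z}\frac{P(z,\zeta)}{M(\zeta)},\qquad
x=x(z)=\frac{|\re z|}{|z|}.$$
Then $P(z,0)\le W(z)\le1/|\im z|$ and $W(-z)=W(\bar z)=W(z)$. By Harnack's
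inequality, $\log W$ is Lipschitz for the hyperbolic metric of each
half-plane. Since $P(z,\zeta)\le P(z,0)/(1-x^2)$ and $\mu>4/3$,
\begin{equation}\label{cone}
W(z)=P(z,0)\quad\text{if } x\le1/2 .
\end{equation}
Put $G=\min(G_1,G_2)$, where $G_1(x)=C(x-x^3/4)$ and
$$G_2(x)=\max\Big\{\frac{1+x}{2x},\ \mu\,\frac{23-20x^2}{30x}\Big\}
\ \text{ if } x^2\le\tfrac12,\qquad
G_2(x)=\frac{1+x}{2x}\ \text{ otherwise}.$$
We claim that
\begin{equation}\label{step}
W(f(z))\le W(z)/G(x)\qquad(0<x<1).
\end{equation}

We may assume $\re z>0$. Let $\zeta'\in Z$. Since $0$ is not periodic,
$\zeta'\ne c$. So $\zeta'=f(\zeta)$ with $\zeta=is|z|$ or $\zeta=s|z|$, where
$s>0$. A direct computation gives
\begin{equation}\label{id}
\frac{P(f(z),\zeta')}{M(\zeta')}=\frac{P(z,0)}{M(\zeta)}\cdot\frac{4sx}{\Delta},
\qquad \Delta=\frac{|z^2-\zeta^2|^2}{|z|^4}.
\end{equation}
If $\zeta$ is imaginary, then $\Delta=(1-s^2)^2+4s^2x^2$, and
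$$\frac{\Delta}{4sx}\ge\frac{(1-s)^2}{x}+sx\ge x-\frac{x^3}4 .$$
So (\ref{id}) is at most $W(z)/G_1(x)$.

If $\zeta$ is real, then $\Delta/4s=(1+s^2)^2/4s-sx^2$. This is affine in
$x^2$. It is at least $4/(3\sqrt3)>23/30$ at $x^2=0$, and at least
$3^{-3/4}>13/30$ at $x^2=1/2$. Hence it is at least $(23-20x^2)/30$ for
$x^2\le1/2$. Moreover, for real $\zeta$ the quantity (\ref{id}) also equals
$$\frac{P(z,\zeta)}{M(\zeta)}\cdot\frac{4sx}{1+2sx+s^2}\le W(z)\,\frac{2x}{1+x}.$$
So (\ref{id}) is at most $W(z)/G_2(x)$. This proves (\ref{step}).

\emph{Step 2: the mean gain is positive.} We show that
\begin{equation}\label{mean}
\int_0^{\pi/2}\log G(\sin\theta)\,d\theta>0 .
\end{equation}
The function $G_1$ is increasing on $[0,1]$. For $\theta\le\pi/6$ we have
$G_1\le15C/32\le6\mu/5\le G_2$. Also $\log(\sin\theta/\theta)\ge-0.17\theta^2$
and $\log(1-x^2/4)\ge-0.27\theta^2$ there, so
$$\log G\ge\log(C\theta)-0.44\,\theta^2 .$$
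For $\pi/6\le\theta\le\pi/4$, put $\tau=\tan\theta$. The logarithm of
$(23-20\sin^2\theta)/\sin\theta$ decreases at the rate
$1/\tau+40\tau/(23+3\tau^2)\ge1/\tau+20\tau/13>2.48$. Hence
$$\log G\ge\min\Big\{\log\frac{15C}{32},\
\log\frac{13\sqrt2\,\mu}{30}+2.48\Big(\frac\pi4-\theta\Big)\Big\}.$$
For $\theta>\pi/4$, put $\phi=\pi/2-\theta$. Then
$\log G=-\log(1-\tan^2(\phi/2))\ge\phi^2/4$. Integrating these three
minorants gives the following lower bounds, which prove (\ref{mean}).
$$\begin{array}{c|ccc}
(\mu,C)&[0,\pi/6]&[\pi/6,\pi/4]&[\pi/4,\pi/2]\\ \hline
(2,\,4)&-0.158&0.127&0.040\\
(27/16,\,17/4)&-0.126&0.093&0.040
\end{array}$$

Fix $\eta\in(0,1/4)$ so small that $\tilde G(x)=x^{2\eta}G(x)$ still satisfies
(\ref{mean}). We have $G_2\ge x^{-1/2}$, and $x^{2\eta}G_1$ is increasing and
exceeds $1$ at $x=1/2$. So there is $\theta_0\in(0,\pi/6)$ such that
$\tilde G(\sin\theta)<1$ exactly when $\theta<\theta_0$. For
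$\sigma\in(0,1/2)$ put $\varepsilon=\eta\sigma$ and
$$\kappa(\theta)=\big(1-\tilde G(\sin\theta)^{-\sigma}\big)
(\cos\theta)^{\sigma-\varepsilon}.$$
As $\sigma\to0$, the function $\kappa/\sigma$ tends to
$\log\tilde G(\sin\theta)$, with an integrable majorant. Fix $\sigma$ with
$\int_0^{\pi/2}\kappa>0$, and put $\delta=2-\varepsilon$. This number depends
only on $(\mu,C)$. In the lemma we take the larger of the two values.

\emph{Step 3: convexity.}
Let $g_0(z)=|z+i|^{-4}$ in the upper half-plane, and $g_0(\bar z)=g_0(z)$.
For $w\notin\R$ put
$$g_n(w)=\sum_{f^n(z)=w}\frac{g_0(z)}{|(f^n)'(z)|^{\delta}},\qquad
dm_n=\frac{g_n(w)}{|\im w|^{\varepsilon}}\,dA(w),\qquad
E_n=\int W^\sigma dm_n,$$
where $dA$ is area. Since $\sigma+\varepsilon<1$, we have $E_0<\infty$.
Since $|\im f(z)|=x\,|f'(z)|\,|\im z|$, a change of variables and (\ref{step})
give
\begin{equation}\label{push}
E_{n+1}=\int (W\circ f)^\sigma x^{-\varepsilon}dm_n
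\le\int W^\sigma\tilde G^{-\sigma}x^{\varepsilon}dm_n .
\end{equation}

Suppose that $E_n<\infty$, and for $|\theta|<\pi/2$ put
$$A_n(\theta)=\int_0^\infty\big(g_n(ire^{i\theta})+g_n(ire^{-i\theta})\big)\,
r^{\delta-\sigma}\,\frac{dr}r .$$
For every measurable $\Phi\ge0$,
$$\int P(z,0)^\sigma\Phi(x)\,dm_n
=2\int_0^{\pi/2}\Phi(\sin\theta)(\cos\theta)^{\sigma-\varepsilon}
A_n(\theta)\,d\theta .$$
In particular $A_n$ is locally integrable.

All critical values of $f^n$ are real. So each inverse branch of $f^n$ is
holomorphic in the upper half-plane, and it takes no real value there. Hence
$H(u,\theta)=g_n(ie^{u+i\theta})e^{(\delta-\sigma)u}$ is a finite sum of moduli
of holomorphic functions of $u+i\theta$, and is subharmonic. Test $\Delta H\ge0$
against $\chi_1(u/L)\chi_2(\theta)$, where $\chi_1,\chi_2\ge0$ are smooth with
compact support and $\chi_1(0)=1$. Letting $L\to\infty$, we get $A_n''\ge0$ in
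the sense of distributions.

Thus, after a change on a null set, $A_n$ is convex. It is also even, so it
is nondecreasing on $[0,\pi/2)$. Since $\kappa$ changes sign only at
$\theta_0$,
$$\int_0^{\pi/2}\kappa A_n\ge A_n(\theta_0)\int_0^{\pi/2}\kappa\ge0,$$
and the negative part of the first integral is finite. By (\ref{cone}),
$W=P(\cdot,0)$ where $\tilde G<1$, while $W\ge P(\cdot,0)$ everywhere.
Therefore $\int W^\sigma\tilde G^{-\sigma}dm_n\le E_n$.

We combine this with (\ref{push}), using $\tilde G\le C$ and
$1-x^\varepsilon\ge\varepsilon(1-x)$:
$$E_{n+1}\le E_n-\varepsilon C^{-\sigma}\int W^\sigma(1-x)\,dm_n .$$
By induction all the $E_n$ are finite, and
\begin{equation}\label{sum}
\sum_{n\ge0}\int W^\sigma(1-x)\,dm_n<\infty .
\end{equation}

\emph{Step 4: dimension.}
First, $W\ge2/5$ on $J\setminus\R$. Indeed, this holds by (\ref{cone}) at
points of $J$ with $x\le1/2$, and $W(z)\ge W(f(z))$ when $x>1/2$. So the set of
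points of $J\setminus\R$ where $W\ge2/5$ is backward invariant. It contains
the imaginary preimages of $-\beta$, where $\beta$ is the largest fixed point
of $f$. It is therefore dense in $J$, and the claim follows by continuity.

Suppose that $HD(J)>\delta$. Below, $K$ denotes various constants which do not
depend on $n$ or on the points. By Frostman's lemma, $J$ carries a probability
measure $\gamma$ with $\gamma(D(z,r))\le Kr^\delta$. Since $\delta>1$, for
$\gamma$-almost every $z$ all the points $z_n=f^n(z)$ are non-real. On
$D_n=D(z_n,|\im z_n|/4)$ the functions $W$, $1-x$ and $|\im w|$ are comparable
to their values at $z_n$. Hence
$$1-x(z_n)\le K\int_{D_n}W^\sigma(1-x)\,|\im w|^{-2}dA(w).$$
If $w\in D_n$, then $|w|\le3$ and $z_n\in D(w,|\im w|/3)$. By the Koebe
theorem, the preimage of the latter disk under $f^n$ is covered by the disks
$D(v,K|\im w|/|(f^n)'(v)|)$ with $f^n(v)=w$. These points satisfy $|v|\le3$,
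so $g_0(v)\ge4^{-4}$. The preimage thus has $\gamma$-measure at most
$K|\im w|^\delta g_n(w)$. By Fubini's theorem and (\ref{sum}),
$$\int\sum_n\big(1-x(z_n)\big)\,d\gamma(z)
\le K\sum_n\int W^\sigma(1-x)\,dm_n<\infty .$$
So some $z\in J$ has a non-real orbit with $\prod_n x(z_n)>0$. Now
$$|(f^n)'(z)|=\frac{|\im z_n|}{|\im z|}\prod_{j<n}\frac1{x(z_j)} .$$
By the Koebe one-quarter theorem, a fixed disk about $z$ is mapped by every
$f^n$ into $D(z_n,|\im z_n|)\subset D(0,4)$. This contradicts $z\in J$.
\hfill$\square$

\medskip
The remaining arguments are real. The iterates of $f$ have negative Schwarzian
derivative on $\R$. We use the following standard properties of a
diffeomorphism $g$ of an interval $T$ with $Sg\le0$, see \cite{MS}.
\begin{itemize}
\item[(S1)] On a compact subinterval, $|g'|$ takes its minimum at an endpoint.
\item[(S2)] $g'(u)g'(v)\le\big((g(u)-g(v))/(u-v)\big)^2$. The reverse
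inequality holds for $g^{-1}$.
\item[(S3)] If $g(T)=(-a,a)$, then $|g'(w)|\ge\frac{2a}{|T|}(1-g(w)^2/a^2)$.
This follows from the expansion of cross-ratios.
\item[(S4)] The nonlinearity $N_h=h''/h'$ of $h=g^{-1}$ is nondecreasing,
because $N_h'=Sh+N_h^2/2$.
\end{itemize}
We also recall that a smooth monotone map of a compact interval into itself
has a non-repelling cycle.

\paragraph{Proof of Lemma \ref{lreal}.}
Let $\zeta>0$ be precritical, and let $j\ge1$ be minimal with
$|f^j(\zeta)|<\zeta$. Since $0$ is not periodic, $|f^i(\zeta)|>\zeta$ for
$0<i<j$. We show that $|(f^j)'(\zeta)|\ge1$, and that
$|(f^j)'(\zeta)|\ge27/16$ if $f^j(\zeta)=0$. The lemma then follows by
induction on the time needed to reach $0$.

Let $(u,b)$ be the component containing $\zeta$ of the set
$$\{y>0:\ |f^j(y)|<y,\ \ |f^i(y)|>y\ \text{ for }0<i<j\}.$$
It is bounded, and $u>0$ because $f^j(0)\ne0$. At an endpoint $y$ we have
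$|f^i(y)|=y$ for some $0<i\le j$. If $i<j$, the sequence $|f^l(y)|$ has period
$i$ and never drops below $y$. So $|f^j(y)|=y$ in all cases. One of $\pm y$ is
then fixed by $f^j$, so $|(f^j)'(y)|>1$. By (S1), $|(f^j)'(\zeta)|>1$.

Now let $f^j(\zeta)=0$. Choose the sign so that $F=\pm f^j$ increases on
$[u,b]$. Then $F(b)=b$. Let $y_0\ge0$ be the largest critical point of $F$
below $\zeta$. We claim that $F(y_0)<-\zeta$. If $y_0=0$, this holds because
otherwise $F$ would map $[-\zeta,0]$ monotonically into itself. If $y_0>0$,
then $f^i(y_0)=0$ for some $0<i<j$, and $f^i([y_0,\zeta])$ contains $\zeta$ or
$-\zeta$. So $F([y_0,\zeta])$ contains a point of modulus
$|f^{j-i}(\zeta)|>\zeta$, which proves the claim.

Rescale so that $\zeta=1$, and define $h$ on $[-1,b]$ by $h(F(y))=y^2$. Then
$Sh\ge0$, $h(-1)\ge0$, $h(0)=1$ and $h(b)=b^2$. By (S2), the function
$1/(h(y)-1)-1/(h'(0)y)$ is nonincreasing. Comparing its values at $-1$ and $b$
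gives
$$h'(0)\le(1+1/b)^2(1-1/b)\le32/27 .$$
Hence $F'(1)=2/h'(0)\ge27/16$. \hfill$\square$

\section{Proof of Lemma \ref{lcheb}}\label{s3}

Let $c\in\cL$. Since $f$ is infinitely renormalizable, all its real cycles are
repelling. Let $F=\pm f^m$ on $I=[-\beta,\beta]$ be $f$ or one of its
successive renormalizations. Let $p$, $I'$ and $\hat F$ be as in the
introduction. Unless stated otherwise, we rescale so that the positive zero of
$F$ in $I$ is $1$. This does not change $M$.

Put $k=-F(0)\le\beta$, and let $-a\in(-1,0)$ be the negative fixed point. Then
$\beta'\le a$. The absence of non-repelling cycles has three consequences:
$k>1$; $F(u)<u$ for $0\le u<\beta$; and $\beta'=a$ if $p=2$.

Let $\psi:[-k,\beta]\to[0,\beta]$ be the inverse of $F$, and let
$\chi=\psi^{p-1}$. By the definition of the Chebyshev type,
\begin{equation}\label{chi}
F=-\chi\circ F^p\quad\text{on } I'.
\end{equation}

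\paragraph{A class of maps.}
Write $F(u)=\varphi(u^2)$, so that $S\varphi\le0$. We say that $F\in\cE(b)$ if
the inverse $h=\psi^2$ of $\varphi$ extends to a diffeomorphic inverse branch
on $I$, and $N=h''/h'$ satisfies
$$0\le N(y)\le\frac1{2(B-y)}\quad\text{on } I,\qquad B=b\beta .$$
For $f$ itself, $N=0$. We shall prove that all the renormalizations belong to
$\cE(1.76)$.

Assume that $F\in\cE(b)$ with $b\ge1.73$. For $y_1<y_2$ put
$$q=\frac1{h'},\quad Q=q(0),\quad
q[y_1,y_2]=\frac{y_2-y_1}{h(y_2)-h(y_1)},\quad
\rho(y_1,y_2)=\sqrt{\frac{B-y_1}{B-y_2}} .$$
Thus $F'(\psi(y))=2\psi(y)q(y)$. The function $q$ is nonincreasing, and
$q(y)/\sqrt{B-y}$ is nondecreasing. Integrating, with $\rho=\rho(y_1,y_2)$,
\begin{equation}\label{dist}
\frac{2}{1+\rho}\,q[y_1,y_2]\le q(y_2)\le q[y_1,y_2]\le q(y_1)
\le\frac{2\rho}{1+\rho}\,q[y_1,y_2].
\end{equation}
Since $q[-k,0]=k$ and $\rho(-k,0)^2\le1+1/1.73$, we get
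\begin{equation}\label{Qk}
0.886\,k\le Q\le k\le q(-k).
\end{equation}
We also have $\beta=q[0,\beta](\beta^2-1)$ and $a=q[-a,0](1-a^2)$. With
$R(u)=\frac12+\sqrt{\frac14+u^2}$, these identities and $Q\le k\le\beta$ give
\begin{equation}\label{fix}
Q\beta\ge R(Q),\quad\beta\ge\sqrt2,\quad
Q(1-a^2)\le a\le k(1-a^2),\quad k/a\ge R(k).
\end{equation}
Finally, the convexity of $h$ gives
\begin{equation}\label{chord}
h(y)\le\beta^2\,\frac{y+k}{\beta+k}\le\frac{\beta(y+\beta)}2
\qquad(-k\le y\le\beta).
\end{equation}
Taking $y=-a$, we see that $a\le\beta/2$.

\paragraph{The position of the critical value.}
Let $p\ge3$. By (\ref{chi}), $k>\chi(0)=\psi^{p-2}(1)$, and
$\psi(y)\ge\sqrt{1+y/k}$ for $y\ge0$. So $k^2>1+1/k$, and
$k^2>1+\sqrt{1+1/k}\,/k$ if $p\ge4$. With (\ref{Qk}) and (\ref{fix}), this
gives
\begin{equation}\label{k3}
\begin{array}{lll}
k>1.324,&Q>1.173,\quad a>0.66&\quad(p\ge3),\\
k>1.39,&Q>1.231&\quad(p\ge4).
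\end{array}
\end{equation}

Let $p=2$. Then $F(k)\le a$, so $k^2\le h(a)$. In units where $\beta=1$,
(\ref{chord}) gives
$$k^2(1+k)\le k+a,\qquad a^2(1+k)\le k-a .$$
If $k\ge0.84$, the first inequality gives $a/k\ge0.5456$. The second then gives
$1\ge1.5456\cdot0.5456^2+0.5456$, which is false. So $k<0.84$, and the second
inequality gives $a<0.457$. Therefore
\begin{equation}\label{k2}
2a+k<1.76\,\beta,\qquad Q\ge0.9\,k,\qquad q(-k)\le1.1\,k .
\end{equation}
The last two bounds are in the usual normalization. They follow from
(\ref{dist}), since $\rho(-k,0)^2\le1+0.84/1.73<(11/9)^2$.

Let $\hat k$ be the number $k$ for the normalized map $\hat F$, so that
$\hat k=F(k)/\psi(-1)$. We have $F(k)\le Q(k^2-1)$ and
$\psi(-1)^2\ge(k-1)/q(-k)$. Hence $\hat k^2\le1.1\,k^3(k+1)^2(k-1)$. Since
$\hat k>1$, we obtain
\begin{equation}\label{boot}
k>1.135,\qquad\text{and}\quad k>1.16\ \text{ if }\ \hat k>1.135 .
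\end{equation}
In particular, $F\in\cE(1.73)$ implies $k>1.135$ and $Q>1$, whatever $p$ is.

\paragraph{Bounds for $F'$.}
From now on, $F\in\cE(1.76)$ and $B=1.76\beta>2.489$. For $0\le y\le\beta$,
\begin{equation}\label{der}
F'(\psi(y))^2=4h(y)q(y)^2\ge4(Q^2+Qy)(1-y/B).
\end{equation}
The right side is concave in $y$. We evaluate it at $0$ and $\beta$, using
$Q\beta\ge R(Q)$ and (\ref{k3}), and obtain
\begin{equation}\label{lam}
F'\ge\lambda\ \text{ on }[1,\beta],\qquad
\lambda=2,\ 2.33,\ 2.4\ \text{ for }\ p=2,\ p=3,\ p\ge4 .
\end{equation}

Next let $\ell=y+k>0$ and $n=N(y)$. By (S4), $0\le N\le n$ on $[-k,y]$, so
\begin{equation}\label{hh}
\frac1\ell\le\frac{h'(y)}{h(y)}\le\frac{n}{1-e^{-n\ell}}
\le\frac1\ell+n\min\Big\{1,\ \frac12+\frac{n\ell}{12}\Big\}.
\end{equation}
Since $N_\psi=N-h'/2h$, it follows that
\begin{equation}\label{Npsi}
-\frac1{2(k+y)}\le N_\psi(y)\le\nu(y):=\frac1{2(B-y)}-\frac1{2(k+y)} .
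\end{equation}
So $\psi$ is concave on $[-k,0]$, and $F$ is convex on $[0,1]$.

By (\ref{dist}), $F'(a)\ge4(k/a-1)/(1+\rho)$, where
$\rho^2=\rho(-k,-a)^2\le2.76/(1.76+a/k)$. Here $k/a\ge R(1.135)>1.74$. We have
$\rho<1.11$ if $k/a\le2$, and $\rho<1.26$ in any case. Hence
\begin{equation}\label{14}
F'\ge1.4\quad\text{on }[a,\beta].
\end{equation}

\paragraph{Invariance of the class.}
By (\ref{chi}), the function $h$ of $\hat F$ is $\hat h(-y)=h(-\chi(y))$. It is
defined on all of $I'$, and its nonlinearity is
\begin{equation}\label{Nhat}
\hat N(-y)=N(-\chi(y))\,\chi'(y)-N_\chi(y),\qquad
N_\chi=\sum_{i=0}^{p-2}(N_\psi\circ\psi^i)\,(\psi^i)' .
\end{equation}

\emph{The case $p=2$.} Let $|y|\le a$. By (\ref{k2}), $\nu(y)\le0$. This gives
both $\hat N(-y)\ge0$ and $n\ell\le1/2$. Since $-\psi(y)\le-a\le y$, we have
$N(-\psi(y))\le n$. By (\ref{hh}) and (\ref{14}),
$$\hat N(-y)\le\frac1{2\ell}+n\Big(\frac1{1.4}-1+\frac14+\frac1{48}\Big)
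\le\frac1{2(k+y)} .$$
Thus $\hat F\in\cE(k/a)\subset\cE(1.73)$. It follows that $\hat k>1.135$. Then
$k>1.16$ by (\ref{boot}), so $k/a>1.763$ and $\hat F\in\cE(1.76)$.

\emph{The case $p\ge3$.} We first bound $\beta'$. Since $\chi(\beta')\ge k$,
$$\beta'^2\le\hat h(\beta')-\hat h(-\beta')
\le\frac{\chi(\beta')-\chi(-\beta')}k
\le\frac{\psi(\beta')-\psi(-\beta')}{k\lambda^{p-2}} .$$
Here $\psi(\beta')-1\le\beta'/2.33$ and
$1-\psi(-\beta')\le\beta'/(Q(1+a))$. By (\ref{k3}),
\begin{equation}\label{small}
\beta'\le\frac{0.943}{k\lambda^{p-2}}<0.306,\qquad\psi(-\beta')>0.84 .
\end{equation}

To prove $\hat N\ge0$ it suffices, by (S4), to show that $N_\chi(\beta')\le0$.
For this we use units where $\beta=1$, and put $y_i=\psi^i(\beta')$. We bound
$y_0$ by (\ref{small}) and $\beta\ge\sqrt2$. By (\ref{chord}),
$y_{i+1}\le\sqrt{(1+y_i)/2}$. The function $\nu$ increases with $y$ and with
$k$. We use $k\le y_2$ when $p=3$, and $k\le1$ otherwise. This gives the
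following upper bounds.
$$\begin{array}{c|ccc|cccc}
p&y_0&y_1&y_2&\nu(y_0)&\nu(y_1)&\nu(y_2)&\nu(1)\\ \hline
3&0.22&0.782&0.944&-0.104&0.222&&\\
4&0.084&0.737&0.932&-0.162&0.201&0.346&\\
\ge5&0.035&0.72&0.928&-0.193&0.191&0.342&0.408
\end{array}$$
Since $(\psi^i)'(\beta')\le\lambda^{-i}$, the terms with $i\ge1$ in
$N_\chi(\beta')$ add up to at most $0.096$, $0.144$ and $0.190$ in the three
cases. Hence $N_\chi(\beta')<0$.

We return to the usual normalization and bound $\hat N$ from above. Let
$|y|\le\beta'$. By (\ref{Npsi}) and (\ref{small}), the numbers
$-N_\psi(\psi^i(y))$ with $i\ge1$ are at most $1/4.32$. The same is true of
$N(-\chi(y))\le1/2B$. By (\ref{lam}) and (\ref{14}),
$\sum_{i=1}^{p-1}(\psi^i)'(y)<1.23$. So
$$\hat N(-y)\le\frac1{2(k+y)}+0.285\le\frac1{2(1.76\beta'+y)} .$$
For the last inequality, the worst case is $y=\beta'=0.306$ and $k=1.324$,
where the two fractions differ by more than $0.285$.

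This proves that all the renormalizations of $f$ belong to $\cE(1.76)$.

\paragraph{Levels of precritical points.}
Put $Y=\sqrt{-h(-\beta)}$. The map $F$ sends the segment $i(0,Y]$
diffeomorphically onto $[-\beta,-k)$, and $Y\le\beta$ by (\ref{Qk}). The
corresponding number $Y'$ for $\hat F$ satisfies $F(iY')=-\chi(\beta')$.

We say that a precritical point has \emph{level} $F$ if it lies in
$(\beta',\beta]$ or in $i(Y',Y]$. Since $\beta'\le\beta/2$, every real or
imaginary precritical point has a level, up to sign. If $w$ is a precritical
point in $I$ or in $i(0,Y]$, then $F'(w)\ne0$. Hence $F(w)$ is $0$ or
precritical, and $M(w)=|F'(w)|\,M(F(w))$.

Suppose that $p\ge3$ and that $w$ has level $F$. Let $j\ge1$ be the first time
with $e=F^j(w)\in I'$. We claim that $F^j$ maps a segment $T\ni w$ of the
corresponding axis diffeomorphically onto $(-a,a)$.

For $1\le l\le j$, let $T_l$ be the component of $I\cap F^{-(j-l)}((-a,a))$
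which contains $F^l(w)$. It is enough to show that no $T_l$ contains $-k$.
Suppose that $T_l$ does. The orbit of $0$ meets $(-a,a)$ only at the times
divisible by $p$, because $\psi^i(I')\subset[a,\beta]$ for $i\ge1$. So $p$
divides $j-l+1$, and $T_{j-p+1}$ meets $F(I')$. Hence
$T_{j-p+1}=-\chi((-a,a))$ and $F^{j-p+1}(w)\in-\chi(I')$. Then $F^{j-p}(w)$
lies in $I'$ or in $i(0,Y']$. This contradicts the choice of $j$ or the level
of $w$, and proves the claim.

By (S3), (\ref{k3}) and (\ref{small}),
\begin{equation}\label{land}
|(F^j)'(w)|\ge\frac{2a}{|T|}\Big(1-\frac{e^2}{a^2}\Big),\qquad
1-\frac{e^2}{a^2}>0.78 .
\end{equation}

\paragraph{Real precritical points.}
Let $v>0$ have level $F$. If $v\ge a$, then $F'(v)\ge1.4$, and $F'(v)\ge2$ when
$F(v)=0$. If $v<a$, then $p\ge3$, and $T\subset(0,a)$ because the orbit of $a$
avoids $(-a,a)$. So (\ref{land}) gives $|(F^j)'(v)|\ge1$, and
$|(F^j)'(v)|\ge2$ when $e=0$. By induction on the time needed to reach $0$, we
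conclude that
$$M\ge2\quad\text{at all real precritical points.}$$

We shall also need the following inequality, for every precritical
$v\in(0,\beta)$:
\begin{equation}\label{edge}
(2\beta-k-v)\,M(v)^2\ge2\beta .
\end{equation}
It is clear if $v\le\beta/2$. If $\beta/2<v<1$, then $v>a$, so $M(v)\ge2.8$,
while $2\beta-k-v\ge\beta-1\ge0.29\beta$.

If $v=1$, then $M(v)=2Q$, and we must show that
$$4Q^2(1-1/\beta)+4Q^2(1-k/\beta)\ge2 .$$
By (\ref{fix}), $1/\beta\le(R(Q)-1)/Q\le1-1/(2Q)+1/(8Q^2)$. So the first term is
at least $2Q-1/2$, which suffices when $Q\ge5/4$. When $Q<5/4$, we use
$k/\beta\le Q/(0.886\sqrt2)\le0.8\,Q$. The second term is then at least
$3.2\,(5/4-Q)$, which again suffices.

Finally let $v>1$. By (\ref{dist}), $q[0,\beta]\ge Q/2>1/2$, so $\beta<3$. Hence
$$\beta-F(v)\le F'(v)(\beta-v)\frac{\beta+v}{2v}\le F'(v)^2(\beta-v).$$
So (\ref{edge}) for $v$ follows from (\ref{edge}) for $F(v)$, and we conclude
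by induction.

\paragraph{Imaginary precritical points.}
Let $iy$ have level $F$, and put $u=-F(iy)$. We must show that $M(iy)\ge4$.

\emph{The case $p\ge3$.} The interval $-F(T)$ lies in
$(k,\beta)\subset(\chi(0),\beta)$. It contains none of the points $\psi^l(a)$,
whose orbits avoid $(-a,a)$. Since $a>0.66$, we have
$\psi(a)-a\le1+a/2.33-a\le a$. So $|F(T)|\le a/2.33^2$ by (\ref{lam}). As
$q\ge k$ on $[-\beta,-k]$, we get $|T|^2\le|F(T)|/k$. Therefore
$$2a/|T|\ge2\cdot2.33\sqrt{ka}>4.3 .$$
By (\ref{land}), $M(iy)>4.3$ if $e=0$, and $M(iy)>4.3\cdot0.78\cdot2$
otherwise.

\emph{The case $p=2$.} Here $u=\psi(t)$, where $t\in(a,\beta)$ is precritical.
Put $d=F(k)\in(0,a]$. We have
$$|F'(iy)|^2=\frac{4(u-k)\,q(-u)^2}{q[-u,-k]}\ge4(u-k)\,q(-k).$$
For $s\in\{d,a\}$ we also have $u-k\ge u-\psi(s)\ge(t-s)/(2u\,q[s,t])$. Since
$F'(u)=2uq(t)$, (\ref{dist}) gives
\begin{equation}\label{imag}
M(iy)^2\ge4\,q(-k)\,(t-s)\,\frac{2}{1+\rho(s,t)}\,F'(u)\,M(t)^2 .
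\end{equation}

We collect the constants. We know that $k>1.16$ and $Q>1.044$, and
(\ref{fix}) gives $a>0.62$. The factor $2/(1+\rho(s,t))$ is always at least
$0.79$. It is at least $0.872$ if $t\le1$, and at least $0.943$ if $s=a$ and
$t=1$. By (\ref{der}), $F'(u)\ge2.25$ if $t\le1$. Finally,
$$q(-k)\,a\ge k/a-1>0.763,\qquad q(-k)(1-a)\ge k(1-a)>0.396 .$$
The last inequality is clear if $a\le0.658$. Otherwise it follows from
$k(1-a)\ge a/(1+a)$, see (\ref{fix}). There are now four possibilities.

\begin{enumerate}
\item $t>1$. Then $M(t)\ge4$ and $F'(u)\ge2$. With $s=a$,
$$M(iy)^2\ge4\cdot0.396\cdot0.79\cdot2\cdot16>16 .$$

\item $t=1$ and $Q\ge1.1$. Then $M(t)=2Q$. With $s=a$,
$$M(iy)^2\ge4\cdot0.396\cdot0.943\cdot2.25\cdot2.2^2>16 .$$

\item $t=1$ and $Q<1.1$. Then $k<11/9$ by (\ref{k2}), so
$d\le Q(k^2-1)<0.544$. With $s=d$,
$$M(iy)^2\ge4\cdot1.16\cdot0.456\cdot0.872\cdot2.25\cdot2.088^2>16 .$$

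\item $a<t<1$. Then $v=-F(t)\in(0,a)$ is precritical, and $M(t)=F'(t)M(v)$.
Since $F$ is convex on $[a,1]$ and $F'(t)\ge1.4$,
$$F'(t)(t-d)\ge(a-v)+(a-d).$$
The inequality (\ref{edge}) is invariant under scaling. For $\hat F$ it reads
$(2a-d-v)M(v)^2\ge2a$. So $(t-d)M(t)^2\ge2.8\,a$. With $s=d$,
$$M(iy)^2\ge4\cdot0.763\cdot2.8\cdot0.872\cdot2.25>16 .$$
\end{enumerate}
Thus $f$ has property $(2,4)$. \hfill$\square$

\end{document}
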